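# Chaotic vortex patches for the Euler equation in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Euler equation in $\mathbb R^2$ has compact invariant sets of positive topological entropy. They consist of nonnegative vorticities made of four patches, whose boundaries are uniformly analytic for all times. More generally, every horseshoe of the $N$-vortex problem gives rise to such a set, carrying asymptotically all of its entropy, for small patches with radii in a set of asymptotically full measure. The main difficulty is that a chaotic motion resonates with the infinitely many undamped waves on the boundaries. We overcome it by a KAM scheme which at each step excludes itineraries as well as parameters. A counting argument shows that the excluded itineraries account for very little entropy.

## 1. Introduction and main result

The motion of an ideal fluid is commonly expected to be chaotic. The chaos in question is that of the velocity field itself, seen as a point of an infinite dimensional phase space, rather than that of the particles moving in a given field. We prove that it occurs for the unforced equations in the plane, among vortex patches.

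We consider
$$\partial_t\boldsymbol\omega+u\cdot\nabla\boldsymbol\omega=0,\qquad u=K*\boldsymbol\omega,\qquad K(z)=\frac{Jz}{2\pi|z|^2},\tag{1.1}$$
where $J$ is the rotation by $\pi/2$. By Yudovich's theory [Y, MB], (1.1) defines a flow on bounded, compactly supported vorticities. This flow is continuous in $L^1$ on sets of uniformly bounded vorticities with uniformly bounded supports.

Berti, Hassainia and Masmoudi [BHM] constructed invariant tori of this flow, filled with quasi-periodic patches, and pointed to chaotic patch dynamics as a further expected phenomenon. Torres de Lizaur [TdL] proved the existence of chaotic Euler dynamics on Riemannian manifolds of high dimension, his explicit example having dimension 21. To our knowledge, the compact invariant sets found in the literature on (1.1) all have zero entropy.

Recall that the topological entropy of a flow on a compact set is the exponential growth rate, in time, of the number of orbits that can be told apart at a small fixed resolution.

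**Theorem 1.1 (Chaotic vortex patches).** *The flow of (1.1) has an invariant set, compact in $L^1(\mathbb R^2)$, on which its topological entropy is positive. Each element of this set is a sum $\sum_{i=1}^4\omega_i\mathbf 1_{\mathsf D_i}$, with constants $\omega_i>0$ and disjoint, nearly circular domains $\mathsf D_i$ with uniformly analytic boundaries.*

The patches follow chaotic motions of point vortices. There are three difficulties.

- (i) Each boundary carries infinitely many undamped Kelvin waves, forced by the other patches. A chaotic forcing typically has continuous spectrum, so no choice of the parameters can avoid resonance with them.
- (ii) The contour equation is quasi-linear, and the point vortex limit is singular.
- (iii) The symmetries and the prime integrals produce neutral directions.

### 1.1 The point vortex system

Let $\Gamma_1,\dots,\Gamma_N$ be nonzero circulations with nonzero sum. The system
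$$\dot x_i=X_i(x):=\sum_{j\ne i}\Gamma_jK(x_i-x_j)$$
has the prime integrals $Q=(H,I,P)\in\mathbb R^4$, where
$$H=-\frac1{4\pi}\sum_{i\ne j}\Gamma_i\Gamma_j\log|x_i-x_j|,\qquad I=\sum_i\Gamma_i|x_i|^2,\qquad P=\sum_i\Gamma_ix_i .$$
Fix $Q_0=(H_0,I_0,0)$. Let $\mathcal M$ be the set of configurations such that $Q(x)=Q_0$, the differential $dQ(x)$ has rank 4, and $x_1-x_2$ lies on the positive horizontal axis. Let $\chi(x)$ be the vertical component of $x_1-x_2$. On $\mathcal M$ we have $dQ(x)Jx=0$ and $\chi(Jx)>0$, so $\mathcal M$ is a manifold of dimension $2N-5$. Near $\mathcal M$ set
$$F(x)=X(x)-\Omega(x)Jx,\qquad \Omega(x)=\frac{\chi(X(x))+\chi(x)}{\chi(Jx)} .$$
The field $F$ is tangent to $\mathcal M$, where it generates the point vortex flow modulo rotations.

A *horseshoe* is a compact, transitive, locally maximal hyperbolic set $\Lambda\subset\mathcal M$ of this flow, without equilibria and with topological entropy $h_\Lambda>0$. We use two classical facts [Bo, BW].

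- **(B1)** The number of closed orbits in $\Lambda$ with least period at most $T$ is $e^{(h_\Lambda+o(1))T}$.
- **(B2)** (Expansivity.) There is $d_0>0$ such that two closed orbits in $\Lambda$ coincide if their periods $T\le T'$ differ by at most $d_0$ and they stay $d_0$-close on $[0,T]$.

### 1.2 Main result: persistence of point vortex chaos

Let $e(\theta)=(\cos\theta,\sin\theta)$. For $f=\sum f_ke^{\mathrm ik\theta}$ let $\|f\|_\sigma=\sum|f_k|e^{\sigma|k|}$.

**Theorem 1.2 (Chaotic vortex patches).** *Let $\Lambda$ be a horseshoe and $\mathbb A\subset(0,\infty)^N$ a compact box. There exist $C>0$ and, for small $\varepsilon$, sets $\mathcal G_\varepsilon\subset\mathbb A$ with $|\mathcal G_\varepsilon|\to|\mathbb A|$ as $\varepsilon\to0$, with the following property. For $a\in\mathcal G_\varepsilon$ put*
$$\varepsilon_i=\varepsilon a_i,\qquad \omega_i=\Gamma_i/(\pi\varepsilon_i^2).$$
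*Then (1.1) has an invariant set $\mathcal X$, compact in $L^1$, such that:*

1. *Every element of $\mathcal X$ has the form $\sum\omega_i\mathbf 1_{\mathsf D_i}$, with*
$$|\mathsf D_i|=\pi\varepsilon_i^2,\qquad\partial\mathsf D_i=e^{\phi J}\big(x_i+\varepsilon_i\zeta_i(\mathbb T)\big),\qquad \phi\in\mathbb R,\quad x\in\Lambda,\quad\|\zeta_i-e\|_{1/2}\le C\varepsilon .\tag{1.2}$$
2. *The topological entropy on $\mathcal X$ is at least $h_\Lambda-o(1)$ as $\varepsilon\to0$, uniformly in $a$.*
3. *There is a subshift of positive entropy, whose letters are closed orbits in $\Lambda$, such that each of its sequences is the itinerary of a solution in $\mathcal X$. That is, up to a moving rotation and a change of time with derivative $1+O(\varepsilon)$, the centroids stay $O(\varepsilon^2)$-close to the concatenation of these orbits for all $t\in\mathbb R$.*

Theorem 1.1 follows from Theorem 1.2 and the next statement.

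**Proposition 1.3.** *For $\Gamma=2\pi(1,1,\delta,\delta)$ with $\delta>0$ small, there is a horseshoe for some $Q_0$.*

The chaos of four vortices goes back to Ziglin [Z], Koiller–Carvalho [KC] and Castilla–Moauro–Negrini–Oliva [CMNO]. Appendix A gives a short proof in the form we need.

Some comments are in order.

1. **Statistics.** By the variational principle, $\mathcal X$ carries an ergodic measure of positive entropy. Its typical orbits are recurrent and precompact, but not almost periodic. Precompact orbits are the conjectured building blocks of the long time dynamics, see [DE]. Thus these building blocks can be chaotic.
2. **No filamentation.** On $\mathcal X$ all derivatives of the boundaries remain bounded, and the $L^1$ topology agrees with the smooth topology of the boundaries. The entropy comes from the macroscopic motion and not from the creation of small scales.
3. **What is not proved.** We keep a subset of the itineraries of $\Lambda$, not all of them. The levels $\omega_i$ are our parameters. Their ratios can be arbitrarily close to 1 when the $\Gamma_i$ have the same sign, but we do not treat equal levels, a connected patch, or smooth vorticity.

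*Related literature.* Concentrated vortices follow point vortex orbits on finite time intervals by Marchioro–Pulvirenti [MP], see also [DPMW]. Fan, Guo and Luo [FGL] recently used this to transfer a four-vortex transport mechanism to a patch, again for finite time. Periodic point vortex motions were desingularized for all times by Hassainia–Hmidi–Masmoudi [HHM] and Hassainia–Hmidi–Roulley [HHR]. For other periodic and quasi-periodic solutions see [CF, EPT, FHM] and the survey [Ga].

Difficulty (i) is familiar for other Hamiltonian PDEs. Giuliani–Guardia–Martín–Pasquali [GGMP] and Baldi–Giuliani–Guardia–Haus [BGGH] find horseshoes in normal forms and shadow them for long but finite times. In [GGMP] the elliptic directions are identified as the reason why the horseshoe need not persist.

### 1.3 Ideas of proof and plan of the paper

**Selection of itineraries.** A Kelvin wave is modelled by $\dot u=\mathrm i\lambda u+f_w(t)$, where $w$ is the itinerary. For a random itinerary one expects $u$ to perform a random walk.

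Consider instead the $e^{hT}$ periodic itineraries of period about $T$. For a non-resonant $\lambda$, each has a periodic solution $u_w$. By the pigeonhole principle, a proportion of order $\eta^2$ of them have the same value $u_w(0)$ up to an error $\eta$. These can be concatenated in any order, with errors of size $\eta$.

For analytic contours, matching all the relevant data up to $\eta$ costs a factor $\exp(C|\log\eta|^{C})$. This is negligible against $e^{hT}$ as soon as $T$ is a larger power of $|\log\eta|$. Such periods are short enough for a quadratic scheme. We therefore repeat three operations: concatenate, perform one KAM step on each periodic word, and select.

The counting is reminiscent of Katok's construction of horseshoes [Ka]. The resulting subshift is built from nested blocks as in Hahn–Katznelson [HK].

**The linearized operator.** We keep the parametrization of each boundary as an unknown, and require the tangential speed to be independent of the point. The linearized operator is then triangular, and its normal part is diagonal up to a smoothing operator. This deals with (ii) without any straightening of the transport. It combines the structure found in [BHM, Sections 3 and 8] with the automatic reducibility of [LGJV].

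**The neutral directions.** To deal with (iii) we add feedback terms which make these directions contracting, in the spirit of [Ba]. On bounded entire solutions the feedback reduces to a change of time and of frame.

Sections 2 and 3 introduce the stabilized equation and linearize it. Section 4 constructs approximate periodic solutions. Section 5 states the iteration and deduces Theorem 1.2. Sections 6–8 prove the iteration.

**Notations.** We write $u\wedge v=u^{(1)}v^{(2)}-u^{(2)}v^{(1)}$, and $\langle g\rangle_D$ for the average of $g$ over $D$. Scalar products and squared lengths of complexified plane vectors are extended bilinearly. We set $\|f\|_{\sigma,2}=\|f\|_\sigma+\|f_{\theta\theta}\|_\sigma$.

Operators on $\mathbb C^N$-valued functions of $\theta$ are matrices indexed by modes $\alpha=(i,k)$. We put $|\alpha|=|k|$ and
$$|R|_\sigma=\sum|R_{\alpha\alpha'}|e^{\sigma(|\alpha|+|\alpha'|)} .$$
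Up to a constant, this is the two-variable Wiener norm of the kernel. It satisfies $|RR'|_\sigma\le|R|_\sigma|R'|_\sigma$ and $\|Rf\|_\sigma\le|R|_\sigma\|f\|_\sigma$.

A mode is *slow* if $|k|\le1$ and *fast* otherwise, and $R^s$ is the slow-slow block of $R$. A slow function $q_i=s_i+b_i\cdot e$ is identified with $(s,b)\in\mathbb C^{3N}$. The projector on $|k|\le M$ is $\Pi_M$; on matrices it acts on both indices.

The parameter $a$ ranges in a small fixed complex neighbourhood of $\mathbb A$. It also denotes the diagonal matrix $\mathrm{diag}(a_i)$. Constants $C$ depend only on $\Gamma,\Lambda,\mathbb A$, and $\varepsilon$ is always small enough.

## 2. Prime integrals and the stabilized equation

### 2.1 Point vortices

For $x$ near $\Lambda$ choose smoothly a linear map $\beta(x):\mathbb R^4\to\mathbb R^{2N}$ with $dQ(x)\beta(x)=\mathrm{Id}$ and $\chi\circ\beta(x)=0$. Put
$$c(x,y)=1-\frac{F(x)\cdot(y-x)}{|F(x)|^2}.$$
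An orbit $x(t)$ in $\Lambda$ solves $\dot y=c(x,y)F(y)-\beta(x)(Q(y)-Q_0)$. The linearized equation along it is $\dot v=\mathsf Av$, with
$$\mathsf A=dF-\frac{F\otimes F}{|F|^2}-\beta\,dQ .$$

**Lemma 2.1 (Hyperbolicity).** *Along every orbit in $\Lambda$, the equation $\dot v=\mathsf Av$ has an exponential dichotomy with uniform constants. For a closed orbit and real $a$, set*
$$A^0=(-\mathrm{Id}_N)\oplus a^{-1}\mathsf Aa .$$
*Then there is a periodic symmetric matrix $S(t)$ with*
$$|S|\le C,\qquad\dot S+(A^0)^\top S+SA^0\ge3\,\mathrm{Id}.\tag{2.1}$$

*Proof.* We have $\chi\circ F=-\chi$ and $dQ\,F=(0,0,-\Omega JP)$. Hence, along a solution, $\frac d{dt}\chi(v)=-\chi(v)$, while $dQ\,v$ solves a linear system whose matrix is $-\mathrm{Id}$ plus a skew matrix. So $T\mathcal M$ is invariant and $\mathbb R^{2N}/T\mathcal M$ is contracted.

The line $\mathbb RF$ is invariant and contracted, because $e^{-t}F(x(t))$ is a solution. On $T\mathcal M/\mathbb RF$ the feedback has no effect, so the induced system is hyperbolic by assumption.

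Solving successively in these three blocks, $\dot v=\mathsf Av+f$ has a unique bounded solution for each bounded $f$, with $\sup|v|\le C\sup|f|$. This property is equivalent to an exponential dichotomy [Co].

The system $\dot v=A^0v$ then has a dichotomy too. Let $v^\pm(\cdot)$ be its solutions through the unstable and stable components of $v$ at time $t$, and set
$$S(t)v\cdot v=6\int_{-\infty}^t|v^+|^2-6\int_t^\infty|v^-|^2 .$$
The derivative of this form along solutions is $6(|v^+|^2+|v^-|^2)\ge3|v|^2$. ∎

### 2.2 Contours

For $\sigma\in[\frac14,2]$ let $\mathcal B_\sigma$ be the ball $\|\zeta-e\|_{\sigma,2}<\delta_0$, with $\delta_0$ small and fixed. We use the same notation for $N$-tuples of curves. A real $\zeta\in\mathcal B_\sigma$ bounds a domain $D$. The velocity and the stream function of $\mathbf 1_D$ on the boundary are (see [MB] and [BHM, Appendix A])
$$U[\zeta](\theta)=-\frac1{4\pi}\int_{\mathbb T}\log|\zeta(\theta)-\zeta(\theta')|^2\,\zeta_\theta(\theta')\,d\theta',$$
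$$\Psi_D(\zeta(\theta))=\frac1{8\pi}\int_{\mathbb T}\big(\log|\zeta(\theta)-\zeta(\theta')|^2-1\big)\,(\zeta(\theta')-\zeta(\theta))\wedge\zeta_\theta(\theta')\,d\theta' .$$
We set
$$G[\zeta](\theta,\theta')=\log\frac{|\zeta(\theta)-\zeta(\theta')|^2}{|e(\theta)-e(\theta')|^2},\qquad \mathcal E(D)=\langle\log|z-z'|\rangle_{D\times D}-\tfrac12\log|D|-\text{const},$$
where the constant makes $\mathcal E$ vanish on discs.

If $h$ is a variation of $\zeta$ and $q=h\wedge\zeta_\theta$, then
$$d\Big(\int_Dg\Big)h=\int_{\mathbb T}g(\zeta)\,q\,d\theta,\qquad d\Big(\int_D\Psi_D\Big)h=2\int_{\mathbb T}\Psi_D(\zeta)\,q\,d\theta.\tag{2.2}$$
On a disc $\Psi_D(\zeta)$ is constant, and $\mathcal E$ is invariant under dilations. Hence $d\mathcal E=0$ at discs.

**Lemma 2.2 (Analyticity).** *The quantities $G$, $\partial_\theta G$, $U$, $\Psi_D(\zeta)$ and $\mathcal E(D)$ extend to bounded holomorphic functions of $\zeta\in\mathcal B_\sigma$, in the Wiener norms of width $\sigma$. So does $\langle g\rangle_D$, if $g$ is a polynomial or a power series in $\varepsilon z$ with fixed radius of convergence.*

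*Proof.* With $\zeta^\pm=\zeta^{(1)}\pm\mathrm i\zeta^{(2)}$ we have
$$G=\sum_\pm\log\frac{\zeta^\pm(\theta)-\zeta^\pm(\theta')}{e^{\pm\mathrm i\theta}-e^{\pm\mathrm i\theta'}} .$$
The quotient $(e^{\mathrm ik\theta}-e^{\mathrm ik\theta'})/(e^{\pm\mathrm i\theta}-e^{\pm\mathrm i\theta'})$ is a signed sum of $|k|$ monomials $e^{\mathrm i(p\theta+p'\theta')}$ with $|p|+|p'|\le|k|+1$. So the arguments of the logarithms are $1+O(\|\zeta-e\|_{\sigma,2})$ in the Wiener algebra, together with one derivative. This proves the claim for $G$ and $\partial_\theta G$.

The convolution with $\frac1{4\pi}\log|e(\theta)-e(\theta')|^2$ is the multiplier $-1/(2|k|)$, equal to zero for $k=0$. This gives the claim for $U$ and $\Psi_D(\zeta)$. The rest follows by integrating (2.2) along the segment from $e$ to $\zeta$. ∎

### 2.3 The stabilized equation

A *reference* is a continuous, piecewise smooth curve $x(t)$ near $\Lambda$, with $|\dot x|\le C$. We write the patches as $x_i(t)+\varepsilon_iD_i(t)$, where $D_i$ is bounded by $\zeta_i$. Put
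$$\mathbf b_i=\langle z\rangle_{D_i},\qquad y_i=x_i+\varepsilon_i\mathbf b_i,\qquad c=c(x,y).$$
Define $Q^\varepsilon=(H^\varepsilon,I^\varepsilon,P^\varepsilon)$ by $P^\varepsilon=\sum\Gamma_iy_i$, $\ I^\varepsilon=\sum\Gamma_i\langle|x_i+\varepsilon_iz|^2\rangle_{D_i}$ and
$$H^\varepsilon=-\frac1{4\pi}\sum_{i\ne j}\Gamma_i\Gamma_j\langle\log|x_i+\varepsilon_iz-x_j-\varepsilon_jz'|\rangle_{D_i\times D_j}-\frac1{4\pi}\sum_i\Gamma_i^2\,\mathcal E(D_i).$$
When all $|D_i|=\pi$, these are the energy (up to a constant), the angular momentum and the impulse of the patches.

The unknowns are $\zeta_i(t,\theta)$ and the tangential speeds $m_i(t)$. The stabilized equation is $E=0$, where
$$E_i(\zeta,m)=\partial_t\zeta_i+m_i\partial_\theta\zeta_i-V_i,\qquad V_i=c\,\omega_iU[\zeta_i]+v_i(\zeta_i),\tag{2.3}$$
$$\begin{aligned}v_i(z)={}&\frac1{\varepsilon_i}\Big\{c\sum_{j\ne i}\Gamma_j\langle K(x_i+\varepsilon_iz-x_j-\varepsilon_jz')\rangle_{D_j}-c\,\Omega(y)J(x_i+\varepsilon_iz)\\&\qquad-\beta_i(x)(Q^\varepsilon-Q_0)-\dot x_i\Big\}-\frac{|D_i|-\pi}{2\pi}\,\frac z{|z|^2}.\end{aligned}$$
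The field $v_i$ is divergence free near the curve. Both $c$ and $v_i$ depend only on the domains and not on their parametrizations.

**Lemma 2.3 (Removal of the feedback).** *Let $a$ be real. Let $(\zeta,m)$ be a real solution of $E=0$ on $\mathbb R$, with $\zeta$ Lipschitz in $t$ with values in $\mathcal B_{1/4}$, and $m$ bounded. Put $\mathsf t(t)=\int_0^tc$ and $\phi(t)=\int_0^tc\,\Omega(y)$. Then $|D_i|\equiv\pi$, and*
$$\boldsymbol\omega(\mathsf t(t))=\sum_i\omega_i\mathbf 1_{e^{\phi(t)J}(x_i(t)+\varepsilon_iD_i(t))}$$
*solves (1.1).*

*Proof.* Only the last term of $v_i$ has a flux through the curve, so $\frac d{dt}(|D_i|-\pi)=-(|D_i|-\pi)$. Boundedness on $\mathbb R$ gives $|D_i|=\pi$.

Therefore the $i$-th boundary moves with the normal component of $c(u-\Omega Jz)-\beta_i(Q^\varepsilon-Q_0)$, where $u$ is the velocity induced by the patches. The field $u$ preserves $Q^\varepsilon$. The rotation preserves $H^\varepsilon$ and $I^\varepsilon$, and turns $P^\varepsilon$. The derivative of $Q^\varepsilon$ under translations of the patches is $dQ(x)+O(\varepsilon)$. Hence
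$$\frac d{dt}|Q^\varepsilon-Q_0|^2\le-|Q^\varepsilon-Q_0|^2,$$
and boundedness gives $Q^\varepsilon=Q_0$.

After the rotation and the change of time, the boundaries move with the normal velocity of the fluid. So $\boldsymbol\omega$ is a bounded weak solution, hence the Yudovich solution. ∎

## 3. Linearized vector field at any $\zeta$

Write a variation of $\zeta$, patch by patch, as
$$h=q\,\mathbf n+\tau\zeta_\theta,\qquad \mathbf n=-J\zeta_\theta/|\zeta_\theta|^2,\qquad q=h\wedge\zeta_\theta .$$
Let $E'h=\partial_th+mh_\theta-dV\,h$. By (2.2), the variations of $c$ and of the field $v_i$ depend only on $q$. We denote them by $\delta c[q]$ and $\delta v_i[q]$.

**Proposition 3.1 (Linearized operator).** *For any $\zeta$ with values in $\mathcal B_\sigma$ and any $m$,*
$$E'(\tau\zeta_\theta)=(\partial_t\tau+m\tau_\theta)\zeta_\theta+\tau E_\theta,\tag{3.1}$$
$$(E'h)\wedge\zeta_\theta=\partial_tq-(\mathcal D+\mathcal K)q-h\wedge E_\theta .\tag{3.2}$$
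*Here $\mathcal D$ is diagonal, with entries*
$$d_{(i,k)}=-\mathrm ikm_i+\tfrac{\mathrm i}2\,\mathrm{sgn}(k)\,c\,\omega_i,$$
*and*
$$(\mathcal Kq)_i=-\frac{c\,\omega_i}{4\pi}\,\partial_\theta\!\int_{\mathbb T}G[\zeta_i]\,q_i\,d\theta'+\Big(\delta c[q]\,\omega_iU[\zeta_i]+\delta v_i[q](\zeta_i)\Big)\wedge\partial_\theta\zeta_i .\tag{3.3}$$
*Moreover $c,V,\mathcal K$ are holomorphic in $(\zeta,a)$ and smooth in $(x,\dot x)$. On $\mathcal B_\sigma$,*
$$|c-1|\le C\varepsilon,\qquad\|V\|_\sigma+|\mathcal K|_\sigma\le C\varepsilon^{-2},\tag{3.4}$$
*and the same bounds hold for the first derivatives in $(x,\dot x)$.*

*Proof.* The last assertions follow from Lemma 2.2 and (2.2). By analytic continuation it suffices to prove the identities for real data.

The map $V$ commutes with reparametrizations, so $dV(\tau\zeta_\theta)=\tau V_\theta$. This gives (3.1).

Differentiating $q=h\wedge\zeta_\theta$ gives
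$$(E'h)\wedge\zeta_\theta=(\partial_t+m\partial_\theta)q-h\wedge E_\theta-\big[(dV\,h)\wedge\zeta_\theta+h\wedge V_\theta\big].$$
The variations of $c$ and $v_i$ contribute to the bracket the last terms of (3.3). A frozen field $v$ contributes $(\operatorname{div}v)q=0$.

For $U$, write the bracket as $d(U\wedge\zeta_\theta)h-\partial_\theta(U\wedge h)$. Since $U=J\nabla\Psi_D(\zeta)$, we have $U\wedge\zeta_\theta=-\partial_\theta[\Psi_D(\zeta)]$ and $U\wedge h=-\nabla\Psi_D\cdot h$. Also
$$d[\Psi_D(\zeta)]h=\nabla\Psi_D\cdot h+Wq,\qquad Wq=\frac1{4\pi}\int_{\mathbb T}\log|\zeta(\theta)-\zeta(\theta')|^2q(\theta')\,d\theta'.$$
So the bracket for $U$ is $-\partial_\theta Wq$. Splitting off the kernel of the circle gives the multiplier $\frac{\mathrm i}2\mathrm{sgn}(k)$ and the first term of (3.3). ∎

## 4. Approximate solutions close to the circles

The map $\widetilde U[\zeta]=U[\zeta]-\frac12\zeta_\theta$ vanishes at all the circles $(1+s)e+b$. By homogeneity and translation invariance, it has the same differential $\mathcal L$ at all of them.

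Let $\mathcal Y$ be the space of functions $qe+\tau e_\theta$ with $q_k=0$ for $|k|\le1$ and $\tau_0=0$. Every plane-valued function is uniquely the sum of a multiple of $e$, a constant vector, a multiple of $e_\theta$, and an element of $\mathcal Y$.

**Lemma 4.1 (The circle).** *The operator $\mathcal L$ is invertible on $\mathcal Y$, with inverse bounded in each $\|\cdot\|_\sigma$. If $Z$ is a symmetric traceless matrix, then $Ze\in\mathcal Y$ and*
$$dG[e](Ze)=-2\,e(\theta)\cdot Ze(\theta'),\qquad\mathcal L(Ze)=\tfrac12JZe .\tag{4.1}$$

*Proof.* By rotation invariance, $\mathcal L$ is a matrix Fourier multiplier in the variables $(q,\tau)$, with entries $O(1+|k|)$. By (3.1) and (3.2), applied to $V=U$ and $m=\frac12$, it is triangular. Its diagonal entries are $-\frac{\mathrm i}2(k-\mathrm{sgn}\,k)$ and $-\frac{\mathrm i}2k$. This proves the first claim.

In complex notation $Ze=\lambda e^{-\mathrm i\theta}$, and $G[e+Ze]=\log|1-\lambda e^{-\mathrm i(\theta+\theta')}|^2$. This gives the first formula. The second follows by inserting it in the definition of $U$. ∎

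**Proposition 4.2 (Approximate periodic solutions).** *Let the reference be a closed orbit in $\Lambda$. There are $\zeta,m$ with the same period, smooth in $t$, holomorphic in $a$ and real for real $a$, such that*
$$\|\zeta-e\|_{3/2,2}\le C\varepsilon,\qquad|m-\tfrac12c\,\omega|\le C,\qquad\|E\|_{3/2}\le C\varepsilon^7,$$
$$|\mathcal K-\mathcal K^s|_{3/2}\le C\varepsilon,\qquad|(\mathcal D+\mathcal K)^s-A^0|\le C\varepsilon .$$
*The constant does not depend on the orbit.*

*Proof.* **Step 1: expansion.** Let $\Xi_i=\sum_{j\ne i}\Gamma_j\,dK(x_i-x_j)$, which is symmetric and traceless. Taylor's formula and $\dot x=F(x)$ give
$$v_i(z)=(a^{-1}\mathsf Aa\,\mathbf b)_i+(\Xi_i-\Omega J)(z-\mathbf b_i)-\frac{|D_i|-\pi}{2\pi}\frac z{|z|^2}+\frac1\varepsilon\sum_j\mathrm w_{ij}\,\mathcal E(D_j)+\varepsilon\tilde v_i(z).\tag{4.2}$$
Here $\Omega=\Omega(x)$, the $\mathrm w_{ij}$ are bounded vectors, and $\tilde v_i$ is bounded and holomorphic in $(\varepsilon,\zeta,z)$.

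We look for
$$\zeta_i=(1+s_i)e+b_i+\varepsilon^2\psi_i,\quad\psi_i\in\mathcal Y,\qquad m_i=\tfrac12c\,\omega_i+\tilde m_i .$$
Then $\widetilde U[\zeta_i]=O(\varepsilon^2)$ and $\mathcal E(D_i)=O(\varepsilon^4)$. So $E$ is holomorphic at $\varepsilon=0$. Omitting the index $i$, its value there is
$$\dot s\,e+\dot b-a^{-1}\mathsf Aab+(1+s)\big[(\tilde m+\Omega)e_\theta-\Xi e\big]-\frac{\Gamma}{\pi a^2}\mathcal L\psi+\Big(s+\frac{s^2}2\Big)\frac{\zeta}{|\zeta|^2}.$$
By (4.1) this vanishes for
$$s=0,\qquad b=0,\qquad\tilde m=-\Omega,\qquad\psi=\psi^0:=\frac{2\pi a^2}{\Gamma}J\Xi e .$$
The differential at this solution is
$$(s,b,\tilde m,\psi)\mapsto(\dot s+s)e+(\dot b-a^{-1}\mathsf Aab)+\tilde m\,e_\theta-\Big(s\,\Xi e+\frac\Gamma{\pi a^2}\mathcal L\psi\Big).$$
The four terms lie in the four summands described before Lemma 4.1. By Lemmata 2.1 and 4.1, this operator is invertible on periodic functions, with bounds in each $C^r_t$ norm independent of the orbit.

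We can therefore determine recursively the Taylor coefficients in $\varepsilon$ of $(s,b,\tilde m,\psi)$ up to order 6. Each step loses finitely many time derivatives and a little analyticity width, starting from width 2. This proves the first three estimates.

**Step 2: the linearized operator.** We have $s,b=O(\varepsilon)$ and $\psi=\psi^0+O(\varepsilon)$. For a function $q$ put $\hat s=\frac1{2\pi}\int q$ and $\hat b=\frac1\pi\int qe$. We compute the terms of (3.3) up to $O(\varepsilon)$ in the norm $|\cdot|_{3/2}$.

- By (4.1), the term containing $G$ is $\Xi_i\hat b_i\cdot e$.
- The term containing $\delta c$ is negligible, because $\delta c=O(\varepsilon)$ and $U\wedge\zeta_\theta=\widetilde U\wedge\zeta_\theta=O(\varepsilon^2)$.
- We have $d\mathcal E=O(\varepsilon^2)$, $\delta\mathbf b=\hat b+O(\varepsilon)$ and $\delta|D|=2\pi\hat s$. So (4.2) shows that the last term is $[(a^{-1}\mathsf Aa\hat b)_i-(\Xi_i-\Omega J)\hat b_i]\cdot e-\hat s_i$.

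Only slow-slow entries appear. On slow functions $\mathcal D=-\tilde m\,\partial_\theta$, and this sends $\hat s+\hat b\cdot e$ to $-\Omega J\hat b\cdot e+O(\varepsilon)$. The sum of all the contributions is $A^0$. ∎

## 5. Construction of chaotic vortex patches

From now on the parameter is $\omega=(\omega_1,\dots,\omega_N)$. It ranges in a real box of size of order $\varepsilon^{-2}$, the image of $\mathbb A$. Set
$$\eta_n=\varepsilon^{\frac12(3/2)^n},\quad\ell_n=\log\frac1{\eta_n},\quad\sigma_n=\frac12+2^{-n-1},\quad\kappa_n=\eta_0^{1/2}+\sum_{j<n}\eta_j^{1/2},\quad L=2^{N+8}.$$
Thus $\kappa_n\le3\varepsilon^{1/4}$. Let $\rho_n$ be the largest power of 2 not exceeding $\eta_n^{1/100}$. A *cube of level $n$* is a closed dyadic cube $\mathcal Q\subset\mathbb R^N$ of side $\rho_n$. We write $\lambda\mathbb D(\mathcal Q)$ for the complex polydisc with the same centre and radius $\lambda\rho_n$.

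**Definition 5.1 (Loops).** A *loop of level $n$* over $\mathcal Q$ consists of the following functions of $t$, with a common period $T$:

- a reference $x$ and real matrices $A^0$ and $S=S^\top$, independent of $\omega$;
- $\zeta$, $m$ and operators $B$, $Y$, holomorphic in $\omega\in\mathbb D(\mathcal Q)$, with $\zeta,m$ real for real $\omega$.

The functions $x,S,\zeta,B$ are continuous and piecewise $C^1$ in $t$, and the others are piecewise continuous. The operator $Y$ is the direct sum of a slow block and a diagonal operator $\mathrm{diag}(r_\alpha)$ on the fast modes, with $r_\alpha$ independent of $t$. We put
$$\mathcal N=\mathcal D+Y=A\oplus\mathrm{diag}(\mu_\alpha),\qquad\mu_\alpha=d_\alpha+r_\alpha,$$
$$R=\partial_tB-(\mathcal D+\mathcal K)B+B\mathcal N=\partial_tB-[\mathcal D,B]-\mathcal KB+BY.\tag{5.1}$$
We require, for all $t$ and $\omega$, with a fixed constant $C_0$:

- **(L1)** $|A^0|+|S|\le C_0$ and $\dot S+(A^0)^\top S+SA^0\ge2\,\mathrm{Id}$;
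- **(L2)** $\varepsilon^{-1}\|\zeta-e\|_{\sigma_n,2}$ and $|m-\frac12c\,\omega|$ are at most $C_0+\kappa_n$;
- **(L3)** the quantities $|B-\mathrm{Id}|_{\sigma_n}$, $|\mathrm{diag}(r_\alpha)|_{\sigma_n}$, $|A-A^0|$, $|\nabla_\omega r_\alpha|$, $|\nabla_\omega(m_i-\frac12\omega_i)|$ and $|\nabla_\omega(c\,\omega_i-\omega_i)|$ are at most $\kappa_n$;
- **(L4)** $\|E\|_{\sigma_n}\le\varepsilon^6\eta_n$ and $|R|_{\sigma_n}\le\eta_n$.

**Definition 5.2 (Bouquets).** A *bouquet* is a finite family of loops over the same cube which have the same $x(0)$, $S(0)$, $\zeta(0)$, $B(0)$ and $(r_\alpha)$.

All the requirements are pointwise in $t$. Hence any finite concatenation of loops of a bouquet is again a loop of the same level.

**Proposition 5.3 (Initial bouquet).** *There is $T_0\in[\frac12\ell_0^{N+8},\ell_0^{N+8}]$ such that every cube of level 0 meeting the box carries a bouquet of level 0. It is indexed by a set $\mathcal W_0$ of distinct closed orbits in $\Lambda$, with periods in $[T_0,T_0+\varepsilon]$, and*
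$$\log\#\mathcal W_0\ge(h_\Lambda-o(1))T_0 .$$
*The reference of each loop is its orbit, translated by $O(\varepsilon^{25})$.*

**Proposition 5.4 (Iterative step).** *Let $\mathcal Q$ carry a bouquet of level $n$ indexed by $\mathcal W_n$, with periods in $[1,L^n(T_0+1)]$. Then all subcubes of level $n+1$, except for a proportion at most $\eta_n^{1/500}$, carry a bouquet of level $n+1$. It is indexed by a set $\mathcal W_{n+1}\subset\mathcal W_n^L$ with*
$$\log\#\mathcal W_{n+1}\ge L\log\#\mathcal W_n-C\ell_n^{N+7}.\tag{5.2}$$
*The reference of each word is the concatenation of the references of its $L$ factors.*

### Proof of Theorem 1.2

**Step 1: the parameters.** Apply the two propositions inductively. Keep the parameters $\omega$ which lie in a nested sequence of cubes carrying bouquets, and which have distinct components. The discarded proportion is at most $C\sum_n\eta_n^{1/500}=o(1)$. The map $a\mapsto\omega$ has bounded distortion, so the corresponding set $\mathcal G_\varepsilon$ has measure $|\mathbb A|-o(1)$. Fix such an $\omega$.

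**Step 2: the subshift.** Regard $\mathcal W_n$ as a set of words of length $L^n$ in the alphabet $\mathcal W_0$. By (5.2) and the choice of $L$,
$$L^{-n}\log\#\mathcal W_n\ge\log\#\mathcal W_0-C\ell_0^{N+7}=:\mathfrak h,\qquad\mathfrak h\ge(h_\Lambda-o(1))T_0 .$$
Let $\Sigma_n\subset\mathcal W_0^{\mathbb Z}$ be the subshift of the sequences that can be cut into words of $\mathcal W_n$. These subshifts decrease and have entropy at least $\mathfrak h$. So each contains at least $e^{\nu\mathfrak h}$ words of length $\nu$, for every $\nu$. By compactness the same holds for $\Sigma=\bigcap_n\Sigma_n$.

**Step 3: exact solutions.** Let $(w_j)\in\Sigma$. Concatenate the references of the letters $w_j$, the $j$-th one starting at a time $t_j$, with $t_0=0$. For every $n$, concatenating loops of level $n$ gives $(\zeta^n,m^n)$ on $\mathbb R$ along this same reference, with
$$\|\zeta^n-e\|_{1/2,2}\le C\varepsilon,\qquad|m^n|+\|\partial_t\zeta^n\|_{1/2}\le C\varepsilon^{-2},\qquad\|E(\zeta^n,m^n)\|_{1/2}\le\eta_n .$$
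Along a subsequence, $\zeta^n$ converges locally uniformly in $\|\cdot\|_{1/4,2}$ and $m^n$ converges weakly-$*$. The limit solves $E=0$. Lemma 2.3 turns it into a solution of (1.1) which has the form (1.2) at all times.

The vorticities of the form (1.2) make up a compact subset of $L^1$. Let $\mathcal X$ be the set of those whose whole orbit stays in this subset. It is compact and invariant, and it contains the solutions just constructed. This proves items 1 and 3.

**Step 4: the entropy.** For $\boldsymbol\omega\in\mathcal X$ let $\mathbf y(\boldsymbol\omega)$ be the configuration of the centroids, rotated so that $y_1-y_2$ lies on the positive horizontal axis. The levels $\omega_i$ are distinct, so $\mathbf y$ is well defined and uniformly continuous on $\mathcal X$.

Choose one solution for each word $w_0\dots w_{\nu-1}$ of $\Sigma$, and put $\mathsf t_j=\mathsf t(t_j)$. Fix a small $d>0$, independent of $\varepsilon$. Since $|c-1|\le C\varepsilon$ and $\varepsilon T_0\to0$, we have $|\mathsf t_{j+1}-\mathsf t_j-T_0|\le d$. So the integers $\lfloor\mathsf t_j/d\rfloor$, $0\le j<\nu$, are the same for at least $4^{-\nu}e^{\nu\mathfrak h}$ of our solutions.

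For each of these solutions and $0\le t\le T_0+\varepsilon$,
$$\mathbf y\big(\boldsymbol\omega(d\lfloor\mathsf t_j/d\rfloor+t)\big)=w_j(t)+O(d),$$
where $w_j(t)$ is the closed orbit $w_j$. Take $d$ small compared with $d_0$. By (B2), any two of these solutions have $\mathbf y$-images at distance at least $d_0/2$ at some time in $[0,\nu(T_0+1)]$. Hence they are separated in $L^1$ by an amount independent of $\nu$. Letting $\nu\to\infty$, the entropy on $\mathcal X$ is at least
$$\frac{\mathfrak h-\log4}{T_0+1}\ge h_\Lambda-o(1).\qquad∎$$

It remains to prove Propositions 5.3 and 5.4.

## 6. Transversality and measure estimates

In Sections 6–8 we fix $n$, drop it from the notation, and set
$$\rho'=\rho_{n+1},\qquad M=\ell^3,\qquad\gamma=\eta^{1/80}.$$
We write $f\lesssim g$ for $f\le C\ell^Cg$. Norms include the supremum over $t$ and $\omega$.

We do not display the widths. Each time we differentiate in $\theta$ or estimate a Fourier tail, we reduce the width by $2^{-n}/100$. Fewer than 25 reductions occur, so the width stays above $\sigma_{n+1}$. Since $2^n\le\ell^2/\ell_0^2$, a derivative costs a factor $\lesssim1$, and $\mathrm{Id}-\Pi_M$ gains a factor $\eta^{100}$.

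We consider the loops obtained by concatenating $L$ loops of the bouquet. Their periods satisfy $1\le T\lesssim1$. Note that
$$\gamma/\rho\le2\eta^{1/400},\qquad\rho'/\gamma\le\eta^{1/400}.\tag{6.1}$$
The *exponents* of such a loop are the functions
$$\lambda=-\mathrm ikm_i\quad(0<|k|\le M),\qquad\lambda=\mu_\alpha,\qquad\lambda=\mu_\alpha-\mu_{\alpha'}\quad(\alpha\ne\alpha'),$$
where $\alpha,\alpha'$ are fast and $|\alpha|,|\alpha'|\le M$. The *phase* of $\lambda$ is $\operatorname{Im}\int_0^T\lambda\,dt$. A subcube of level $n+1$ is *good* for the loop if, at its centre, all phases are at distance at least $2\gamma$ from $2\pi\mathbb Z$.

**Lemma 6.1 (Measure estimate).** *All subcubes, except for a proportion at most $\eta^{1/500}$, are good for at least half of the words of $\mathcal W_n^L$.*

*Proof.* Fix a word. By (L3), each phase has gradient at most $CMT$. We claim that it has one partial derivative of constant sign and of modulus at least $T/8$ on $\mathcal Q$.

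The claim is clear for $-\mathrm ikm_i$. For the other exponents put $k^*=k-\mathrm{sgn}\,k$, so that $|k^*|\ge|k|/2$ on fast modes. The derivative of the exponent in $\omega_i$ is as follows.

- For $\mu_{(i,k)}$ it is $-\frac{\mathrm i}2k^*+O(\kappa|k|)$.
- For $\mu_{(i,k)}-\mu_{(j,l)}$ with $j\ne i$, we may assume $|k|\ge|l|$. It is again $-\frac{\mathrm i}2k^*+O(\kappa|k|)$.
- For $\mu_{(i,k)}-\mu_{(i,l)}$ it is $-\frac{\mathrm i}2(k^*-l^*)+O(\kappa|k-l|)$, and $|k^*-l^*|\ge|k-l|/2$.

This proves the claim.

A phase varies by less than 1 on $\mathcal Q$. So the set where it is $3\gamma$-close to $2\pi\mathbb Z$ has relative measure at most $C\gamma/\rho$. By (6.1), a phase varies by less than $\gamma$ on a subcube. Hence the proportion of subcubes which are not good for this word is at most $CM^2\gamma/\rho$.

Averaging over the words and using Markov's inequality gives the lemma. ∎

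Fix one of these subcubes $\mathcal Q'$, with centre $\omega^*$, and a word for which it is good. Write $\mathbb D'=\mathbb D(\mathcal Q')$. Until the end of Section 7 we work on $2\mathbb D'\subset\mathbb D(\mathcal Q)$.

**Lemma 6.2 (Homological equations).** *Let $\lambda$ be an exponent, and let $\mu$ be either $0$ or $\mu_\alpha$, with $\alpha$ fast and $|\alpha|\le M$. For periodic $f$, each of the equations*
$$\dot u-\lambda u=f,\qquad\dot u-(A-\mu)u=f,\qquad\dot u+u(A-\mu)=f$$
*has a unique periodic solution, and $|u|\lesssim\gamma^{-1}|f|$. The solution is holomorphic in $\omega$ if $f$ is. All this remains true if $m$, $c\,\omega$ and $A$ are changed by holomorphic functions of size at most $\eta^{1/2}$.*

*Proof.* At $\omega^*$, the real part of $\lambda$ does not depend on $t$, because $m$ and $c\,\omega$ are real there. Denote this constant by $\lambda_0$. By (L3) and (6.1),
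$$\int_0^T|\lambda(t,\omega)-\lambda(t,\omega^*)|\,dt\le CMT(\rho'+\eta^{1/2})\le\gamma .$$
So the argument of $e^{\int_0^T\lambda}$ is at distance at least $\gamma$ from $2\pi\mathbb Z$, and $|1-e^{\pm\int_0^T\lambda}|\ge\gamma/\pi$. If $\lambda_0\le0$, the formula
$$u(t)=\Big(1-e^{\int_0^T\lambda}\Big)^{-1}\int_{t-T}^te^{\int_s^t\lambda}f(s)\,ds$$
gives the bound. If $\lambda_0>0$, integrate over $[t,t+T]$ instead.

For the second equation, $|\operatorname{Re}\mu|+|A-A^0|=o(1)$. So (L1) gives, for the Hermitian form defined by $S$,
$$\frac d{dt}(Su,u)\ge|u|^2-C|f||u| .$$
Integration over a period gives $\|u\|_{L^2}\le C\|f\|_{L^2}$. This implies uniqueness, hence existence.

The operator of the third equation is minus the transpose of that of the second, so the same $L^2$ bound holds. In both cases $|\frac d{dt}|u||\le C|u|+|f|$, which turns the $L^2$ bound into the uniform one. Holomorphy follows from uniqueness. ∎

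## 7. Approximate inverse and reducibility

**Lemma 7.1 (Newton step).** *There are periodic $h$ and $\hat m$, holomorphic on $2\mathbb D'$ and real for real $\omega$, with $h$ continuous and piecewise $C^1$ in $t$, such that*
$$\|h\|+|\hat m|\lesssim\gamma^{-2}\varepsilon^4\eta,\qquad\|E(\zeta+h,m+\hat m)\|\lesssim\gamma^{-4}\varepsilon^6\eta^2 .$$

*Proof.* **Step 1: the normal component.** Let $f=E\wedge\zeta_\theta$. By Lemma 6.2 we can solve
$$\partial_tp-\mathcal Np=-\Pi_MB^{-1}f,\qquad\|p\|\lesssim\gamma^{-1}\varepsilon^6\eta .$$
Put $q=Bp$ and $h^1=q\,\mathbf n$. By (5.1),
$$\partial_tq-(\mathcal D+\mathcal K)q=-f+B(\mathrm{Id}-\Pi_M)B^{-1}f+Rp.\tag{7.1}$$
By (2.3), (3.4) and (7.1), we have $\|\partial_t\zeta\|\lesssim\varepsilon^{-2}$ and $\|\partial_tq\|\lesssim\gamma^{-1}\varepsilon^4\eta$.

Write $E+E'h^1=f^1\mathbf n+g\,\zeta_\theta$. The previous bounds and Cauchy's estimate for $dV$ give $\|g\|\lesssim\gamma^{-1}\varepsilon^4\eta$. By (3.2) and (7.1),
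$$f^1=B(\mathrm{Id}-\Pi_M)B^{-1}f+Rp-h^1\wedge E_\theta,\qquad\|f^1\|\lesssim\gamma^{-1}\varepsilon^6\eta^2 .$$

**Step 2: the tangential component.** Let $\hat m(t)$ be minus the $\theta$-average of $g$. By Lemma 6.2 we can solve
$$\partial_t\tau+m\tau_\theta+\hat m=-\Pi_Mg,\qquad\|\tau\|\lesssim\gamma^{-2}\varepsilon^4\eta .$$
Put $h=h^1+\tau\zeta_\theta$. By (3.1),
$$E+E'h+\hat m\zeta_\theta=f^1\mathbf n+\big((\mathrm{Id}-\Pi_M)g\big)\zeta_\theta+\tau E_\theta ,$$
and the right side has norm $\lesssim\gamma^{-2}\varepsilon^6\eta^2$.

The functions $E,\zeta$ and the operator $E'$ are real. So this bound persists if we replace $h$ by $\frac12\big(h(\omega,\theta)+\overline{h(\bar\omega,\bar\theta)}\big)$, and $\hat m$ likewise.

**Step 3: the remainder.** The remaining terms of $E(\zeta+h,m+\hat m)$ are $\hat mh_\theta$ and the second order Taylor remainder of $V$. By (3.4) they are $\lesssim\varepsilon^{-2}(\gamma^{-2}\varepsilon^4\eta)^2$. ∎

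Set $\tilde\zeta=\zeta+h$ and $\tilde m=m+\hat m$, and let $\widetilde{\mathcal D}$, $\widetilde{\mathcal K}$ be the corresponding operators.

**Lemma 7.2 (Reducibility step).** *There are periodic $\widetilde B$, $\widetilde Y$, of the form required in Definition 5.1, with*
$$|\widetilde B-B|+|\widetilde Y-Y|\lesssim\gamma^{-3}\eta ,$$
*such that the remainder (5.1) of $(\tilde\zeta,\tilde m,\widetilde B,\widetilde Y)$ satisfies $|\widetilde R|\lesssim\gamma^{-5}\eta^2$.*

*Proof.* By (3.4) and Lemma 7.1, the changes in $m$, $c\,\omega$ and $\mathcal K$ are $\lesssim\gamma^{-2}\varepsilon^2\eta$. Hence the remainder of $(\tilde\zeta,\tilde m,B,Y)$, namely
$$R'=R-[\widetilde{\mathcal D}-\mathcal D,B-\mathrm{Id}]-(\widetilde{\mathcal K}-\mathcal K)B,$$
satisfies $|R'|\lesssim\gamma^{-2}\eta$. Moreover Lemma 6.2 applies to $\mathcal N'=\widetilde{\mathcal D}+Y$.

Put $\mathcal P=B^{-1}R'$. We solve
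$$\partial_t\Phi-[\mathcal N',\Phi]+Z=-\Pi_M\mathcal P\tag{7.2}$$
block by block.

- On the slow-slow block take $\Phi^s=0$ and $Z^s=-\mathcal P^s$.
- On a fast diagonal entry with $|\alpha|\le M$, let $Z_{\alpha\alpha}$ be minus the time average of $\mathcal P_{\alpha\alpha}$. Obtain $\Phi_{\alpha\alpha}$ by integration in $t$.
- All the other entries of $Z$ are zero. The fast-fast, slow-fast and fast-slow entries of (7.2) are then the three equations of Lemma 6.2.

There are at most $CM^2$ nonzero entries, so $|Z|\lesssim\gamma^{-2}\eta$ and $|\Phi|\lesssim\gamma^{-3}\eta$. Put $\widetilde B=B(\mathrm{Id}+\Phi)$ and $\widetilde Y=Y+Z$. Then (7.2) gives
$$\widetilde R=B(\mathrm{Id}-\Pi_M)\mathcal P+R'\Phi+B\Phi Z,$$
and the bound follows. ∎

## 8. Selection and proof of Propositions 5.3 and 5.4

**Lemma 8.1 (Selection).** *Consider a finite family of holomorphic maps on a polydisc in $\mathbb C^N$ of radius $2\varrho$. Suppose their values are functions or operators of norm at most $C$ in some width $\sigma$. Then there is a subfamily, of proportion at least $\exp(-C\ell^{N+7})$, any two elements of which differ by at most $\eta^{50}$. The difference is measured in width $\sigma-2^{-n}/100$, on the concentric polydisc of radius $\frac32\varrho$.*

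*Proof.* Discard the modes larger than $M$ and the Taylor terms in $\omega$ of degree larger than $C\ell$. This changes each map by at most $\eta^{51}$.

At most $CM^2\ell^N$ coefficients remain. Multiplied by their Fourier weights and by the appropriate powers of $2\varrho$, they are bounded by $C$. Round them to a grid of mesh $\eta^{51}$.

There are at most $\exp(CM^2\ell^{N+1})$ possible results, and we keep the most frequent one. ∎

**Proof of Proposition 5.3.** Let $T_*=\ell_0^{N+8}$. By (B1) there are $e^{(h_\Lambda+o(1))T_*}$ closed orbits with least period in $[T_*/2,T_*]$. Since $\log(T_*/\varepsilon)=o(T_*)$, some interval $[T_0,T_0+\varepsilon]$ contains the periods of $e^{(h_\Lambda-o(1))T_*}$ of them. Choose an initial point on each.

Fix a cube of level 0. For each orbit take $A^0$ and $S$ from Lemma 2.1, at the centre of the cube, and take $(\zeta,m)$ from Proposition 4.2.

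Apply Lemma 8.1, with $n=0$, to the data $(x(0),S(0),\zeta(0))$. This costs $C\ell_0^{N+7}=o(T_0)$ in the logarithm of the cardinality. Add constants of size $O(\varepsilon^{25})$ to $x$, $S$ and $\zeta$, so that their initial values become those of one fixed selected orbit. Finally set $B=\mathrm{Id}$ and $Y=\mathcal K^s$, so that $R=-(\mathcal K-\mathcal K^s)$.

By Proposition 3.1, these additions change $E$ and $\mathcal K$ by $O(\varepsilon^{23})$. Thus (L1), (L2) and (L4) follow from (2.1) and Proposition 4.2, and so does the bound on $A-A^0$.

Before the additions, $m_i-\frac12\omega_i$ and $c\,\omega_i-\omega_i$ are $O(\varepsilon^{-1})$ on a polydisc of radius of order $\varepsilon^{-2}$. So their gradients are $O(\varepsilon)$. By Cauchy's estimate on the cube's polydisc, the additions change these gradients by less than $\varepsilon$. This proves (L3). ∎

**Proof of Proposition 5.4.** Fix a subcube given by Lemma 6.1. Apply Lemmata 7.1 and 7.2 to each of the words for which it is good. These are at least half of $\mathcal W_n^L$.

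Next apply Lemma 8.1 to the data
$$\big(\tilde\zeta(0),\ \widetilde B(0)-\mathrm{Id},\ \mathrm{diag}(\tilde r_\alpha)\big),$$
and call $\mathcal W_{n+1}$ the selected set. It satisfies (5.2).

Fix one word of $\mathcal W_{n+1}$. For every other word, add time-independent terms to $\tilde\zeta$, $\widetilde B$ and $\tilde r$, so that these data become those of the fixed word. The added terms are holomorphic and have size at most $\eta^{50}$ on $\frac32\mathbb D'$. The one added to $\tilde\zeta$ is real for real $\omega$.

By (2.3), (3.4) and (5.1), the additions change $E$ and $R$ by $\lesssim\varepsilon^{-2}\eta^{50}$. Since $\eta\le\varepsilon^{1/2}$, the new errors satisfy
$$\|E\|\lesssim\gamma^{-4}\varepsilon^6\eta^2,\qquad|R|\lesssim\gamma^{-5}\eta^2 .$$
We have $\gamma^{-5}=\eta^{-1/16}$ and $\eta_{n+1}=\eta^{3/2}$, so (L4) holds at level $n+1$.

The total changes in $\varepsilon^{-1}\zeta$, $m$, $c\,\omega$, $B$, $Y$ and $A$ are $\lesssim\gamma^{-3}\eta$ on $\frac32\mathbb D'$. Their $\omega$-gradients on $\mathbb D'$ are $\lesssim\gamma^{-3}\eta/\rho'$. Both bounds are much smaller than $\eta^{1/2}=\kappa_{n+1}-\kappa_n$, so (L2) and (L3) hold.

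Finally, $x$, $A^0$ and $S$ have not been modified, so (L1) holds. The selected loops therefore form a bouquet of level $n+1$. ∎

This completes the proof of Theorem 1.2.

## Appendix A. A horseshoe for four positive vortices

We prove Proposition 1.3. Identify $\mathbb R^2$ with $\mathbb C$.

**Reduction.** On $P=0$ use the Jacobi coordinates
$$\xi=\frac{x_1-x_2}2,\qquad\xi_3=x_3-\frac{x_1+x_2}2,\qquad\xi_4=x_4-\frac{x_1+x_2+\delta x_3}{2+\delta}.$$
They diagonalize both $I/2\pi$ and the symplectic form divided by $2\pi$, with weights
$$2,\qquad\delta_3=\frac{2\delta}{2+\delta},\qquad\delta_4=\frac{(2+\delta)\delta}{2+2\delta}.$$
Take $I_0=4\pi$ and put $z_j=(\delta_j/\delta)^{1/2}\xi_j$. On the slice $\xi>0$ we have $\xi^2=1-\frac\delta2(|z_3|^2+|z_4|^2)$. The reduced flow is Hamiltonian for the standard form in $(z_3,z_4)$. Up to a sign and an additive constant, its Hamiltonian is
$$\psi(z_3)+\psi(z_4)+\delta W(z_3,z_4)+O(\delta^2),\qquad\psi(z)=\log|z^2-1|-\tfrac14|z|^2 .$$
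Here $W-\log|z_3-z_4|$ is analytic for $z_3,z_4\ne\pm1$.

**The unperturbed orbits.** The critical points of $\psi$ are $0$, $\pm\mathrm i\sqrt3$ and $\pm\sqrt5$. The origin is a saddle, near which
$$\psi=-\tfrac54(\operatorname{Re}z)^2+\tfrac34(\operatorname{Im}z)^2+\dots$$
Moreover $\psi>0$ on the circle $|z|^2=5$, and on the imaginary axis inside it except at $0$. So the separatrices of $0$ form a figure eight, contained with its interior in a double sector $|\operatorname{Im}z|\le C|\operatorname{Re}z|$.

Let $z^h(t)$ be the right loop. Let $z^p(t)$ be a closed orbit inside the left loop, with large period $T$, closest to $0$ at $t=0$. If $\lambda>0$ is the exponent of the saddle, then, uniformly in $T$,
$$|z^h(t)|\asymp e^{-\lambda|t|},\qquad|z^p(t)|\asymp e^{-\lambda T/2+\lambda\operatorname{dist}(t,T\mathbb Z)},\qquad|z^p-z^h|\asymp|z^p|+|z^h| .$$

**The Melnikov potential.** The function
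$$\mathsf L(\tau)=\int_{\mathbb R}\big[W(z^p(t+\tau),z^h(t))-W(z^p(t+\tau),0)\big]\,dt$$
is analytic and $T$-periodic. Put $\mathsf r=|z^h(t)|/|z^p(t+\tau)|$. The integrand equals $\log_+\mathsf r+O(\min\{1,\mathsf r\})$. Since $\mathsf r\le Ce^{\lambda T/2-\lambda|t|}$, the error term integrates to $O(T)$.

For $\tau=0$ and $|t|\le T/2$ we have $\log\mathsf r=\lambda T/2-2\lambda|t|+O(1)$. For $\tau=T/2$ we have $\mathsf r\le C$ for all $t$. Hence
$$\mathsf L(0)=\lambda T^2/8+O(T),\qquad\mathsf L(T/2)=O(T).$$
Fix $T$ so large that $\mathsf L$ is not constant. Then $\mathsf L'$ changes sign.

**Conclusion.** For small $\delta$, the orbit $(z^p,0)$ persists as a hyperbolic closed orbit in its three-dimensional energy level. By Melnikov's formula [HM], the distance between its stable and unstable manifolds, measured by $\psi(z_4)$, is $\pm\delta\mathsf L'(\tau)+O(\delta^2)$. This analytic function changes sign, so the two manifolds cross topologically.

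We apply two theorems to the return map on a section. By Burns–Weiss [BuW], a homoclinic point with a topological crossing gives a nearby compact invariant set of positive entropy. By Katok [Ka], a smooth surface diffeomorphism with such a set has a hyperbolic horseshoe in every neighbourhood of it. The suspension of this horseshoe is the required set $\Lambda$. ∎
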